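# The filling area conjecture fails for multiples of the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov conjectured that an orientable Riemannian surface which fills the circle of length 2π without shortcuts has area at least 2π. We disprove the version of this conjecture with rational or real coefficients. There is c > 0 such that, for every large Q, the circle taken Q times has an oriented Riemannian filling without shortcuts of area at most (2π − c)Q. Hence no calibration and no area-nonincreasing retraction can prove Gromov's conjecture. This answers two questions of Züst negatively. We also raise the lower bound in Gromov's original problem to 5.69, and to 5.60 without orientability.

## 1. Introduction

Let S¹ = ℝ/2πℤ, with its length metric d. An *isometric filling* is a compact connected Riemannian surface M with ∂M = S¹ and d_M = d on the boundary. Gromov [G] conjectured that every orientable isometric filling has area at least 2π, the area of the hemisphere.

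### Previous results

The conjecture holds for discs [G] and in genus one [BCIK]. For arbitrary topology the known lower bounds are as follows.

| Source | Lower bound |
|---|---|
| Briggs–Wells [BW] | √3π²/4 ≈ 4.274 |
| Züst [Z1], orientable | π²/2 ≈ 4.935 |
| Chen–Li–Zhong [CLZ] | 14ζ(3)/π ≈ 5.357, and 5.401 if orientable |
| Züst [Z2] | 11π²/20 ≈ 5.428, and a bound exceeding 5.5 by linear programming |

A principal approach to arbitrary genus is calibration. Every filling has a 1-Lipschitz map to the injective hull

E(S¹) = {f : S¹ → ℝ : Lip f ≤ 1, f(α) + f(α+π) = π},

which carries the supremum metric and contains the hemisphere. One looks for a closed 2-form of comass one on E(S¹) that restricts to the area form of the hemisphere. Züst [Z1] constructed a form whose comass is stationary along the hemisphere. He formulated the conjecture for real rectifiable currents [Z1, Question 1], and asked whether his finite-dimensional calibrations give bounds tending to 2π [Z2, Question 1.1].

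### New results

**Definition.** A *Q-fold filling* is a compact connected oriented smooth Riemannian surface M with Q boundary components, having positively oriented arclength parametrizations b₁, …, b_Q : S¹ → ∂M, such that

$$d_M(b_i(\alpha),b_j(\beta))\ge d(\alpha,\beta)\qquad\text{for all } i,j,\alpha,\beta. \tag{1}$$

A 1-fold filling is an oriented isometric filling. The rational form of Gromov's conjecture says that every Q-fold filling has area at least 2πQ.

**Theorem A.** *There is c > 0 such that for every sufficiently large Q there is a Q-fold filling of area at most (2π − c)Q.*

Below, mass and comass refer to the inscribed Riemannian area, the largest of the Finsler areas (see [Z1, §2.1]).

**Corollary.**

1. *There is a rectifiable current in E(S¹) with rational multiplicities, boundary S¹ and mass at most 2π − c. Both [Z1, Question 1] and [Z2, Question 1.1] have negative answers.*
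2. *A closed 2-form of comass at most one on E(S¹) has integral at most 2π − c over the hemisphere. There is no area-nonincreasing Lipschitz retraction of E(S¹) onto the hemisphere.*
3. *Round spherical caps of radius slightly less than π/2 are not minimal fillings with rational coefficients, even among Riemannian surfaces.*

The caps in part 3 are simple Riemannian manifolds. Burago and Ivanov conjectured that simple manifolds are minimal fillings. They proved this near the Euclidean metric by constructing volume-nonincreasing retractions [BI2]. By part 3, that method cannot cover all simple metrics, even in constant curvature.

L. C. Young [Y] discovered that multiples of certain curves in ℝ⁴ can be filled at a discount. Burago and Ivanov [BI1] found that flat discs in normed spaces need not minimize Holmes–Thompson area over ℚ. That area is in general smaller than the one considered here, so their example does not give Riemannian fillings.

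Our second theorem limits the discount. For Q = 1 it improves the bounds in the table.

**Theorem B.** *Every Q-fold filling satisfies*

$$\frac{\operatorname{Area}(M)}{Q}\ \ge\ 4+\frac{8+7\zeta(3)-16\ln 2}{\pi}\ >\ 5.69 .$$

*Every isometric filling, orientable or not, has area at least*

$$4+\frac{8-16\ln2}{\pi}+\frac{\pi^3}{12}\ >\ 5.60 .$$

Gromov's original conjecture, the case Q = 1, remains open. Theorem A shows that a proof of it must use that the boundary has multiplicity one. We make no attempt to estimate c or the least possible Q.

### Idea of the construction

Every antipodally symmetric curve near the equator bounds a region of area 2π. Take such a curve of amplitude δ and high frequency k, together with all its phase shifts. The regions they bound will be the sheets of a branched cover.

We join the sheets so that the phase drifts at a small rate ε as one travels around the pole. This changes the distances between opposite boundary points, and we restore them by a conformal factor obtained from the Funk transform. The correction *lowers* the mean area of a sheet by a multiple of kεδ².

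There are two costs per sheet. The branch points cost a multiple of εδ² that does not depend on k. Removing shortcuts along the wavy boundary costs O(δ³). The gain wins if k is large, δ = ε², and ε is small.

## 2. A family of perturbed hemispheres

### 2.1 Notation

On the unit sphere S² let h be the height, λ the longitude, and κ the reflection in the equator. Write dist for the spherical distance.

Fix a smooth even function χ : [−1,1] → [0,1] that vanishes for |h| ≤ 1/4 and near ±1. On [0,1] let it be nondecreasing until it reaches 1 and nonincreasing afterwards. Put

$$A=-\chi(h)\,d\lambda .$$

This smooth 1-form is invariant under κ, the antipodal map, and rotations about the vertical axis.

Let a(u,θ) be the integral of A along a half great circle that starts at latitude u, at angle θ from east towards north. The longitude increases along it if cos θ > 0 and decreases if cos θ < 0. Therefore

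$$I:=-\int_0^\pi a(0,\theta)\sin\theta\cos\theta\,d\theta>0 .$$

**Fix an odd integer k with kI ≥ 20π.**

For small z ∈ ℂ, let y_α(z) be the point of longitude α and latitude

$$u=\operatorname{Re}(ze^{ik\alpha}).$$

Then y_{α+π}(z) = −y_α(z) and y_α(−z) = κy_α(z). Let Γ_z be the curve α ↦ y_α(z), and let D_z be the closed region north of it. The antipodal map exchanges the two sides of Γ_z, so D_z has area 2π.

We restrict z to a closed disc Z about 0. It is chosen so small that Γ_z ⊂ {|h| < 1/16}, and that every great circle meeting {|h| > 1/8} crosses Γ_z transversally in exactly two antipodal points, entering D_z at the one where it heads north.

Let **e**, **n** be the east and north unit vectors at y_α(z). Polar coordinates (r,θ) about this point are given by

$$\gamma_{\alpha,z,\theta}(r)=\cos r\;y_\alpha(z)+\sin r\,(\cos\theta\,\mathbf e+\sin\theta\,\mathbf n),\qquad 0\le r\le\pi .$$

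Thus r = r_α(x,z) = dist(x, y_α(z)). For x ≠ ±y_α(z) put X = ∇ₓr. For a function F(x,z) write

$$\partial_tF(x,z)=\tfrac{d}{dt}\big|_{t=0}F(x,e^{it}z).$$

Call a family of functions φ_α(x,z) *regular* if φ_α(γ_{α,z,θ}(r), z) is smooth in (α,z,θ,r) ∈ S¹ × Z × S¹ × [0,π] and vanishes when r = 0, when r = π, and when z = 0.

### 2.2 The conformal correction

We use Funk's theorem (see [H]). Integration over great circles is an isomorphism of Fréchet spaces from the smooth even functions on S² onto the smooth functions on the space of unoriented great circles. In particular, its inverse preserves smooth dependence on parameters. Using it to correct the lengths of geodesics goes back to the work of Funk and Guillemin [Gu] on Zoll metrics.

**Lemma 1.** *Put φ_{0,α} = r_α. For j = 1, 2, 3 there are regular families φ_{j,α} and smooth functions σ_j on S² × Z such that*

$$X\varphi_{j,\alpha}+A(X)\,\partial_t\varphi_{j-1,\alpha}=\sigma_j . \tag{2}$$

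*Each σ_j is independent of α, even in x, and zero at z = 0. Moreover, for j ≥ 1,*

$$\varphi_{j,\alpha}(-x,z)=\varphi_{j,\alpha+\pi}(x,z)=-\varphi_{j,\alpha}(x,z),\qquad \varphi_{j,\alpha}(\kappa x,-z)=\varphi_{j,\alpha}(x,z). \tag{3}$$

*Proof.* Suppose φ_{j−1} has been constructed, and put

$$\psi_\alpha=A(X)\,\partial_t\varphi_{j-1,\alpha}.$$

This function is supported in {|h| ≥ 1/4}, away from ±y_α(z). It is therefore smooth in (α,x,z), and it vanishes at z = 0.

Both of its factors change sign under α ↦ α+π, and both change sign under x ↦ −x. This follows from (3) and the fact that either substitution replaces r by π − r. Hence ψ_{α+π} = ψ_α, and ψ_α is even in x.

Every great circle C meets Γ_z. Choose α with y_α(z) ∈ C and set

$$G(C,z)=\int_C\psi_\alpha(\cdot,z)\,ds .$$

If C ⊂ {|h| < 1/4}, this is zero for every choice of α. If C meets {|h| > 1/8}, then α is unique modulo π and depends smoothly on (C,z). These two open conditions cover all cases, so G is well defined and smooth.

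By Funk's theorem there is a unique σ_j, even in x, with ∫_C σ_j ds = G(C,z) for all C. It is smooth and vanishes at z = 0. Define

$$\varphi_{j,\alpha}(\gamma_{\alpha,z,\theta}(r),z)=\int_0^r(\sigma_j-\psi_\alpha)(\gamma_{\alpha,z,\theta}(s),z)\,ds .$$

The integrand is even in x and has integral zero over the full great circle. So the integral vanishes at r = π. Thus φ_j is regular and satisfies (2).

The number φ_{j,α+π}(x,z) is the integral of the same function over the rest of the half circle, so it equals −φ_{j,α}(x,z). Applying the antipodal map to that arc shows that it also equals φ_{j,α}(−x,z). Finally, every step of the construction commutes with (x,z) ↦ (κx,−z), which gives the last identity in (3). ∎

For small ε > 0 put

$$\delta=\varepsilon^2,\qquad \sigma=\varepsilon\sigma_1+\varepsilon^2\sigma_2+\varepsilon^3\sigma_3 .$$

Then σ = O(ε³) for |z| ≤ δ. Implied constants never depend on ε. Write ⟨·⟩ for the mean over the circle |z| = δ.

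**Lemma 2.** $\displaystyle\Big\langle\int_{D_z}\sigma(x,z)\,dx\Big\rangle=-\frac{kI}{2}\,\varepsilon^5+O(\varepsilon^6).$

*Proof.* The function ∫_{D_z} σ_j = ½∫_{S²} σ_j is smooth in z and vanishes at 0. Its mean is therefore O(δ²), and the terms j = 2, 3 contribute O(ε⁶).

For j = 1 write u′ = ∂u/∂α, so that ∂ₜu = u′/k. By the first variation of distance,

$$\partial_t r=-\frac{u'}{k}\sin\theta$$

all along γ_{α,z,θ}. The integral of σ₁ over the corresponding great circle is thus

$$G=-\frac{2u'}{k}\,a(u,\theta)\sin\theta .$$

Identify oriented great circles with their poles, and give them the area measure of total mass 4π. The integral of G for this measure is 2π∫_{S²} σ₁ = 4π∫_{D_z} σ₁.

Parametrize the circles in the support of G by the point α and the direction θ ∈ (0,π) at which they enter D_z. By Crofton's formula, the measure is the normal component of the direction, times arclength on Γ_z, times dθ. Since ∂_α y_α = cos u **e** + u′**n**, it equals

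$$(\cos u\sin\theta-u'\cos\theta)\,d\alpha\,d\theta .$$

Therefore

$$2\pi\int_{D_z}\sigma_1=-\frac1k\int_0^\pi\!\!\int_0^{2\pi}a(u,\theta)\,u'\sin\theta\,(\cos u\sin\theta-u'\cos\theta)\,d\alpha\,d\theta .$$

The first term of the integrand is u′ times a function of (u,θ), so its integral in α vanishes. In the second term use a(u,θ) = a(0,θ) + O(|z|) and ∫u′² dα = πk²|z|². This gives

$$\int_{D_z}\sigma_1=-\frac{kI}{2}|z|^2+O(|z|^3).$$

Multiplying by ε proves the lemma. ∎

### 2.3 There are no shortcuts

Let Y = S² × {|z| ≤ δ}. Given a constant Λ > 1, choose a continuous function B(h) with

- 0 ≤ B ≤ Λδ²,
- B = Λδ² for |h| ≤ Λδ,
- B = 0 for |h| ≥ 2Λδ.

Put

$$\rho=1+\sigma+\Lambda\varepsilon^6+B .$$

Define the length of a tangent vector (w,ż) to Y by

$$\|(w,\dot z)\|=\rho\,|w|+2|v|,\qquad v=\dot z-i\varepsilon A(w)z . \tag{4}$$

Thus rotating z at the rate εA(w) is free, and any other motion of z is charged.

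**Lemma 3.** *If Λ is large enough and then ε is small enough, every Lipschitz path in Y from (y_α(z₀), z₀) to (y_β(z₁), z₁) has length at least d(α,β).*

*Proof.* Fix α and omit it from the notation. Put

$$\varphi=\sum_{j=1}^3\varepsilon^j\varphi_j,\qquad f=r+\varphi .$$

The implied constants in this proof do not depend on Λ.

**Step 1: differential inequalities.** In polar coordinates, regularity gives

$$\partial_r\varphi_j=O(|z|),\qquad \partial_\theta\varphi_j=O(|z|\sin r),\qquad \partial_z\varphi_j=O(1).$$

The derivatives of θ in x and z are O(1/sin r), and |d_z r| ≤ 1. Hence, in the coordinates (x,z) and off the set {x = ±y_α(z)},

$$|\nabla_x\varphi|=O(\varepsilon^3),\qquad |d_z\varphi|=O(\varepsilon).$$

In particular f is Lipschitz on Y. Off the same set,

$$df(w,\dot z)=(X+\xi)\cdot w+d_zf(v),\qquad \xi=\nabla_x\varphi+\varepsilon(\partial_tf)A^\sharp ,$$

where A^♯ is the vector field dual to A. We have |ξ| = O(ε³). By (2),

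$$\xi\cdot X=\sigma+\varepsilon^4A(X)\,\partial_t\varphi_3=\sigma+O(\varepsilon^6).$$

For a unit vector w,

$$\xi\cdot(w-X)\le|\xi|^2+\tfrac14|w-X|^2=O(\varepsilon^6)+\tfrac12(1-X\cdot w).$$

So for large Λ every tangent vector satisfies

$$\|(w,\dot z)\|-df\ \ge\ B|w|+\tfrac12(|w|-X\cdot w)+2|v|-d_zf(v).$$

For small ε we have |d_z f| ≤ 2 and |d_z(f − r/2)| ≤ 1. Where |h| ≤ 1/4 we also have v = ż and X·w = dr − d_z r(ż). Consequently, almost everywhere along a Lipschitz path (x,z),

$$\|(\dot x,\dot z)\|\ge \dot f+B|\dot x|, \tag{5}$$

$$\|(\dot x,\dot z)\|\ge \dot f+\tfrac12\big(|\dot x|-\dot r+|\dot z|\big)\qquad\text{where } |h|\le\tfrac14 . \tag{6}$$

At almost every time when x = ±y_α(z), the derivatives of f and r vanish, so both inequalities hold at those times too.

**Step 2: the endpoints.** At the start of the path f = 0. Put p = y_α(z₁), q = y_β(z₁) and ℓ = d(α,β). We claim that

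$$|f(q,z_1)-\ell|\le C\delta^2\sin\ell,\qquad \sin\operatorname{dist}(p,q)\ge\tfrac12\sin\ell, \tag{7}$$

and that p and q lie on a great circle whose pole is within O(δ) of the north pole.

By (3), replacing β by β+π replaces q, f, ℓ by −q, π − f, π − ℓ. So in proving the claim we may assume β = α + ℓ with ℓ ∈ [0,π].

The components y_{α+ℓ}(z)·**e** and y_{α+ℓ}(z)·**n** are smooth in (α,ℓ,z) and vanish at ℓ = 0 and ℓ = π. Their quotients by sin ℓ are therefore smooth, and equal 1 and 0 at z = 0. It follows that the polar coordinates of y_{α+ℓ}(z) are smooth in (α,ℓ,z), with

$$\theta=O(|z|),\qquad \sin r=(1+O(|z|))\sin\ell .$$

This proves the second inequality in (7) and the statement about the pole.

The function f(y_{α+ℓ}(z), z) − ℓ is smooth and vanishes at ℓ = 0 and ℓ = π. So its quotient by sin ℓ is smooth, with derivatives bounded uniformly in ε. The quotient vanishes at z = 0, and it is even in z by the κ-symmetry of r and of the φ_j. Hence it is O(|z|²). This proves the claim.

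**Step 3: paths that stay in {|h| ≤ Λδ}.** Longitude is 2-Lipschitz along paths in this band, so ∫|ẋ| ≥ ℓ/2. By (5) and (7), the length of the path is at least

$$\ell-C\delta^2\ell+\tfrac12\Lambda\delta^2\ell ,$$

which is at least ℓ if Λ ≥ 2C.

**Step 4: paths that leave the band.** Let (x₂,z₂) be the last point of the path with |h| = Λδ. Use (5) before this point and (6) after it. Since dist(y_α(z₂), p) ≤ |z₂ − z₁|, the length is at least

$$f(q,z_1)+\eta/2,\qquad \eta=s_1+s_2-s\ge0,$$

where s₁ = dist(p,x₂), s₂ = dist(x₂,q) and s = dist(p,q).

For large Λ, the statement about the pole gives |det(p,q,x₂)| ≥ ½Λδ sin s. On the other hand, the Gram determinant factors as

$$\det(p,q,x_2)^2=\big(\cos s-\cos(s+\eta)\big)\big(\cos(s_1-s_2)-\cos s\big)\le2\eta(\sin s+\eta).$$

If η ≤ sin s, these inequalities give η ≥ Λ²δ² sin s /16. If η > sin s, the same bound holds because Λδ ≤ 1 for small ε. By (7), the length is at least

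$$\ell-C\delta^2\sin\ell+\tfrac1{64}\Lambda^2\delta^2\sin\ell ,$$

which is at least ℓ for large Λ. ∎

Fix such a Λ. We have σ² = O(ε⁶) and ∫_{S²} B = O(δ³) = O(ε⁶). By Lemma 2,

$$S:=\Big\langle\int_{D_z}\rho^2\,dx\Big\rangle=2\pi-kI\varepsilon^5+O(\varepsilon^6).$$

Now **fix** ε < 1/2 so small that Lemma 3 holds, 1/2 ≤ ρ ≤ 2, and

$$S\le2\pi-19\pi\varepsilon^5. \tag{8}$$

## 3. Proof of Theorem A

We construct a Q-sheeted surface in Y on which the term |v| in (4) is small on average. The first step approximates εA by the phase gradient of a function with vortices, a device familiar from Ginzburg–Landau theory.

**Lemma 4.** *Let μ > 0. For every sufficiently large Q there is a smooth function Φ : S² → ℂ such that:*

- *Φ = 1 on {h ≤ 1/4};*
- *Φ has at least one and at most 2εQ zeros, all nondegenerate;*
- *the 1-form ω = Q⁻¹ d arg Φ − εA satisfies ∫_{h ≥ 1/4} |ω| ≤ μ.*

*Proof.* Choose a partition 1/4 = h₀ < … < h_m < 1 that contains a point where χ = 1, with χ = 0 on [h_m, 1]. Put n_i = −⌊εQχ(h_i)⌋. Then n₀ = n_m = 0 and

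$$\sum_i|n_{i+1}-n_i|=2\lfloor\varepsilon Q\rfloor .$$

Let H be a smooth function equal to 0 on (−∞,−1] and to 1 on [0,∞), with H′ > 0 in between. Put

$$W(s,t)=1-H(s)+H(s)e^{it}.$$

On [−1,0] × S¹ this function has exactly one zero, which is nondegenerate. So |d arg W| is integrable there.

For large Q define

$$\Phi=e^{in_i\lambda}\,W\big(Q(h-h_{i+1}),\,(n_{i+1}-n_i)\lambda\big)\qquad\text{on } h_i\le h\le h_{i+1},$$

and Φ = 1 elsewhere. This function is smooth and has 2⌊εQ⌋ zeros, all nondegenerate.

On each transition band h_{i+1} − 1/Q ≤ h ≤ h_{i+1}, a change of variables shows that ∫|d arg Φ| is bounded independently of Q. These bands therefore contribute O(m/Q) to ∫|ω|. On the rest of {h_i ≤ h ≤ h_{i+1}},

$$\omega=\big(n_i/Q+\varepsilon\chi(h)\big)\,d\lambda .$$

This is uniformly small if the partition is fine and Q is large. Choose the partition first and then Q. ∎

### The surface

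The set

$$\{(x,\tau)\in S^2\times\mathbb C:\ \tau^Q=\Phi(x)\}$$

is a smooth closed surface, because the zeros of Φ are nondegenerate. It is a Q-sheeted cover of S², totally branched over each zero, and hence connected. Near a branch point τ is a coordinate. The orientation pulled back from S² extends across the branch points.

For a small ν ∈ (0,1), map this surface to Y by the Lipschitz map

$$(x,\tau)\mapsto(x,z),\qquad z=\frac{\delta\,\tau}{\max(|\tau|,\nu)} .$$

Over {h ≤ 1/4} there are Q separate sheets. On the j-th sheet z has the constant value z_j = δe^{2πij/Q}. Remove from that sheet the part south of Γ_{z_j}.

The result is a compact connected oriented surface M with Q positively oriented boundary curves

$$b_j(\alpha)=(y_\alpha(z_j),e^{2\pi ij/Q}).$$

By Lemma 3, **any Riemannian metric on M that dominates the pullback of (4) satisfies (1).** We now choose such a metric.

### The metric near the branch points

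For fixed Q and small ν, the set {|τ| ≤ ν} consists of at most 2εQ disjoint discs. On them the pullback of (4) is at most (2δ/ν + C_Q)|dτ|, with C_Q independent of ν. Take ν so small that this is at most (3δ/ν)|dτ|, and use the latter as the length element.

Each disc then has area 9πδ². Their total area is at most

$$18\pi\varepsilon\delta^2Q=18\pi\varepsilon^5Q. \tag{9}$$

### The metric elsewhere

Outside these discs, x is a local coordinate, |z| = δ, and dz = izQ⁻¹ d arg Φ. So the pullback of (4) is ρ|w| + 2δ|ω(w)|. It is dominated by the Riemannian metric

$$g(w,w)=(1+\mu)\Big(\rho^2|w|^2+\frac{4\delta^2}{\mu}\,\omega(w)^2\Big).$$

Since 2ρδ ≤ 1, the area density of g relative to the round metric is

$$(1+\mu)\,\rho\sqrt{\rho^2+4\delta^2|\omega|^2/\mu}\ \le\ (1+\mu)\big(\rho^2+|\omega|/\sqrt\mu\big).$$

Note that ω = 0 on the part of M over {h ≤ 1/4}.

We sum ρ² over the sheets. Over a point with h > 1/4 outside the images of the discs, the Q values of z form a regular polygon on the circle |z| = δ. As Q → ∞, the mean of ρ² over them tends to ⟨ρ²⟩, uniformly in the point. Over {h ≤ 1/4}, the mean over the sheets is a Riemann sum for the continuous function

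$$z\mapsto\int_{D_z\cap\{h\le1/4\}}\rho^2\,dx .$$

Together with Lemma 4 and (9), this gives

$$\frac{\operatorname{Area}(M)}{Q}\le(1+\mu)\big(S+o(1)+\sqrt\mu\big)+18\pi\varepsilon^5\qquad(Q\to\infty).$$

By (8), the right side is less than 2π − 2ε⁵ if μ is small and Q is large.

### Smoothing and boundary length

The metric is continuous on each of finitely many compact pieces that meet along circles. So it is dominated by a smooth metric whose area is larger by an arbitrarily small amount. This preserves (1).

By (1), each b_j has speed m_j(α) ≥ 1. Attach to each boundary component a thin cylinder with metric ds² + m(s,α)²dα², where m ≥ 1 interpolates from m_j to 1. A path in such a cylinder between points labelled α and β has length at least d(α,β). By the triangle inequality for d, condition (1) holds for the new boundary curves, which have unit speed.

Finally, smooth the metric from above near the seams. The area added in these steps is arbitrarily small. We obtain a Q-fold filling of area at most (2π − ε⁵)Q. This proves Theorem A with c = ε⁵. ∎

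## 4. Proof of the Corollary

For a Q-fold filling M put

$$f_\alpha(x)=\min_j d_M(x,b_j(\alpha)). \tag{10}$$

This function is 1-Lipschitz in x and in α. By (1), f_α(b_j(β)) = d(α,β). Hence

$$U(x)=\big(\alpha\mapsto\tfrac12(\pi+f_\alpha(x)-f_{\alpha+\pi}(x))\big)$$

is a 1-Lipschitz map M → E(S¹). It restricts to the standard embedding of S¹ on every boundary component. Take M from Theorem A.

**Part 1.** The current T = Q⁻¹U_#[M] has boundary S¹. Its mass is at most 2π − c, since 1-Lipschitz maps do not increase mass [Z1, §2.1]. This answers [Z1, Question 1].

The polygons S_n ⊂ ℓ_∞ⁿ of [Z2] are images of S¹ under 1-Lipschitz coordinate maps of E(S¹). Pushing T forward gives Fill(S_n) ≤ 2π − c for every n. This answers [Z2, Question 1.1].

**Part 2.** Since E(S¹) is convex, T and the hemisphere differ by a boundary. A closed form, in any sense for which Stokes' theorem holds on Lipschitz chains, has the same integral on both. If its comass is at most one, this integral is at most 2π − c.

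An area-nonincreasing retraction composed with U would be an area-nonincreasing map of degree Q from M to the hemisphere. This is impossible because Area(M) < 2πQ.

**Part 3.** In a cap of radius R < π/2, the boundary points of longitudes α and β are at distance at most d(α,β). So M fills Q times the boundary of the cap without decreasing any boundary distance. The cap has area 2π(1 − cos R), which exceeds Area(M)/Q once 2π cos R < c. ∎

## 5. Proof of Theorem B

We combine the Fourier coordinates of Chen, Li and Zhong [CLZ] with a Crofton inequality. Let M be a Q-fold filling, or a nonorientable isometric filling with Q = 1. For a map F on M write e(F) = ½|dF|², using the Hilbert–Schmidt norm. For planar maps, e(F) ≥ |Jac F|.

### Fourier coordinates

With f_α as in (10), define for odd n ≥ 1 the Lipschitz maps

$$F_n=\frac1\pi\int_0^{2\pi}f_\alpha\,e^{in\alpha}\,d\alpha:\ M\to\mathbb C .$$

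Since |∇f_α| ≤ 1, Bessel's inequality gives Σ e(F_n) ≤ 1 almost everywhere. On the boundary,

$$F_n(b_j(\beta))=-\frac4{\pi n^2}e^{in\beta}.$$

So F_n covers the disc of radius 4/(πn²) with degree nQ. In the nonorientable case it has odd degree mod 2, and so covers that disc at least once.

Write e = e(F₁). Then e ≤ 1, and the area formula applied to F₃, F₅, … gives

$$\int_Me\le\operatorname{Area}(M)-QR, \tag{11}$$

where

$$R=\frac{16}\pi\sum_{n=3,5,\dots}n^{-3}=\frac{14\zeta(3)-16}{\pi}\qquad\text{in the oriented case,}$$

$$R=\frac{16}\pi\sum_{n=3,5,\dots}n^{-4}=\frac{\pi^3}6-\frac{16}\pi\qquad\text{in the nonorientable case.}$$

### A Crofton inequality

Let P : M → S² be a smooth map that sends each b_j(β) to the point of the equator with longitude β. We claim that

$$\int_M\sqrt{e(P)}\ \ge\ 2\pi Q. \tag{12}$$

For almost every ξ ∈ S², the set {P·ξ = 0} is a compact 1-manifold. Its endpoints are the 2Q points b_j(α), b_j(α+π), for some α depending on ξ.

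In the oriented case, orient this set as part of the boundary of {P·ξ > 0}. All the points b_j(α) then have one sign, and all the points b_j(α+π) have the other. So each of its Q arcs joins some b_i(α) to some b_j(α+π). For Q = 1 this needs no orientation. By (1), the set has length at least πQ.

Now take ξ uniformly distributed on S². The variable P(x)·ξ has density ½ at zero. By the coarea formula, the mean length of the set is

$$\frac12\int_M\ \operatorname*{mean}_{\xi\perp P(x),\ |\xi|=1}|dP_x^{\,T}\xi|\ dx\ \le\ \frac12\int_M\sqrt{e(P)},$$

where the last step is the Cauchy–Schwarz inequality. This proves (12).

We apply (12) to the inverse stereographic projection of −πF₁/4. As a function of F₁, this map has conformal factor

$$\varrho=\frac{\pi/2}{1+|\pi F_1/4|^2}\le\frac\pi2 .$$

The map F₁ is a W^{1,2} limit of smooth maps with the same boundary values. So (12) passes to the limit and gives

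$$\int_M\varrho\sqrt e\ge2\pi Q. \tag{13}$$

### Conclusion

The map F₁ covers almost every point of the disc of radius 4/π at least Q times. The integrals of π/2 and of ϱ over that disc are 8 and 8 ln 2. Hence

$$\int_M\Big(\frac\pi2-\varrho\Big)e\ \ge\ 8(1-\ln2)\,Q. \tag{14}$$

Since √e ≤ e + ½(1 − e) and e ≤ 1, we have pointwise

$$\varrho\sqrt e\ \le\ \varrho e+\frac\pi4(1-e)\ =\ \frac\pi4(1+e)-\Big(\frac\pi2-\varrho\Big)e .$$

Integrate this and use (11), (13) and (14):

$$2\pi Q\le\frac\pi2\operatorname{Area}(M)-\frac\pi4QR-8(1-\ln2)Q .$$

Thus

$$\frac{\operatorname{Area}(M)}Q\ge4+\frac{16}\pi(1-\ln2)+\frac R2 .$$

The two values of R give 5.6946… and 5.6001…, as stated. ∎

## References

[BCIK] V. Bangert, C. Croke, S. Ivanov, M. Katz, *Filling area conjecture and ovalless real hyperelliptic surfaces*, Geom. Funct. Anal. 15 (2005), 577–597.

[BI1] D. Burago, S. Ivanov, *On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume*, Ann. of Math. 156 (2002), 891–914.

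[BI2] D. Burago, S. Ivanov, *Boundary rigidity and filling volume minimality of metrics close to a flat one*, Ann. of Math. 171 (2010), 1183–1211.

[BW] J. Briggs, C. Wells, *A discrete view of Gromov's filling area conjecture*, arXiv preprint, February 2026.

[CLZ] L. Chen, X. Li, Y. Zhong, *A Fourier approach to Gromov's filling area conjecture*, arXiv:2609.08251.

[G] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983), 1–147.

[Gu] V. Guillemin, *The Radon transform on Zoll surfaces*, Adv. Math. 22 (1976), 85–119.

[H] S. Helgason, *The Radon Transform*, 2nd ed., Birkhäuser, 1999, Chapter III.

[Y] L. C. Young, *Some extremal questions for simplicial complexes V. The relative area of a Klein bottle*, Rend. Circ. Mat. Palermo 12 (1963), 257–274.

[Z1] R. Züst, *The Riemannian hemisphere is almost calibrated in the injective hull of its boundary*, arXiv:2104.04498.

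[Z2] R. Züst, *Examples of absolutely minimal polyhedral chains in maximum norm spaces*, arXiv:2610.29593.
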